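\documentclass[a4paper,fontsize=11pt,parskip=half,abstract=true]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[left=20mm,right=20mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\pcore}{\operatorname{O}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}

\title{A classification-free proof of Brauer's $k(B)$-Conjecture
for $\pi$-separable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

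\begin{document}
\frenchspacing
\maketitle

\begin{abstract}\noindent
Sambale proved that a $\pi$-block of a $\pi$-separable group with defect group
$D$ has at most $|D|$ irreducible characters. His argument depends on the
$k(GV)$-Theorem and on further consequences of the classification of finite
simple groups. We give a short proof which assumes neither. First we prove the
$k(GV)$-Theorem itself, by building a square root of Knörr's generalized
character out of Gauss sums. A counting argument then extends the result to
arbitrary coprime actions, and the bound for blocks follows.
\end{abstract}

\section{Introduction}

Let $B$ be a $p$-block of a finite group, with defect group $D$.
Brauer~\cite{Brauer} conjectured that the number $k(B)$ of irreducible characters
in $B$ is at most $|D|$. Nagao~\cite{Nagao} showed that the $p$-solvable case
comes down to the inequality $k(GV)\le|V|$, where $V$ is a faithful module in
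characteristic $p$ for a $p'$-group $G$, and $k(GV)$ is the class number of the
semidirect product. This inequality is now the \emph{$k(GV)$-Theorem}. Its proof
was completed by Gluck, Magaard, Riese and Schmid~\cite{GMRS}. It uses the
classification of finite simple groups and is the subject of a
book~\cite{Schmid}.

For a set of primes $\pi$, Slattery~\cite{Slattery1,Slattery2} introduced
$\pi$-blocks of $\pi$-separable groups, and Liu~\cite{Liu} conjectured that
Brauer's bound holds for them too. Sambale~\cite{Sambale} confirmed this by
proving that $k(H\rtimes A)\le|H|$ whenever $A\le\Aut(H)$ has order coprime to
$|H|$, which also settled a question of Pálfy and Pyber~\cite{PP}. He quotes the
$k(GV)$-Theorem when $H$ is elementary abelian. For products of non-abelian
simple groups he uses the orders of their outer automorphism groups, a bound for
their class numbers, the Feit--Thompson Theorem and a bound for permutation
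groups of odd order. A recent sharpening for solvable defect groups by
Yan~\cite{Yan} builds on Sambale's results.

In this note we prove both of Sambale's inequalities in full (Theorems~\ref{pi}
and~\ref{main}) without any of these ingredients. In particular, we obtain a short
proof of the $k(GV)$-Theorem (Theorem~\ref{kGV}), with no analysis of the
structure of $G$ or $V$. Apart from Slattery's basic results on $\pi$-blocks, we
quote only textbook facts on characters, coprime action and Gauss sums.

The method goes back to Knörr~\cite{Knorr}, who bounded $k(GV)$ by means of the
generalized character $\delta(g)=|V:\C_V(g)|$. Gow~\cite{Gow} and
Robinson--Thompson~\cite{RT} exploited square roots of $\delta$ under self-duality
hypotheses on $V$, or on its restriction to the stabilizer of a vector. The
classification was needed to find suitable vectors. Our main observation is that
a suitable $\psi$ with $|\psi|^2=\delta$ exists for \emph{every} $V$, once
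cyclotomic integers are allowed as multiplicities (Proposition~\ref{root}). The
values of $\psi$ are products of Gauss sums of the kind that occur in Kondo's
work~\cite{Kondo} on general linear groups. The integrality of the multiplicities
was suggested by the relation between Gelfand--Graev representations and Brauer
characters (see Helm~\cite{Helm} and Li--Shotton~\cite{LS}). We prove it directly,
with an Euler product modelled on those in the theory of local
constants~\cite{Deligne}. To get from modules to arbitrary groups we use an idea
of Hartley and Turull~\cite[Lemma~2.6.2]{HT}. The remaining reductions follow
Nagao and Sambale. All of these steps are proved below.

\section{Gauss sums and the $k(GV)$-Theorem}

In this section $V$ is an $\FF_p$-space of dimension $n\ge1$ and $G\le\GL(V)$ is
a $p'$-group. Let $\OO$ be the ring of integers of
$K:=\mathbb{Q}(e^{2\pi i/(p|G|)})$, and let $R$ be the ring of $\OO$-linear
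combinations of $\Irr(G)$. Put $\zeta:=e^{2\pi i/p}$.

We fix an isomorphism between $\overline{\FF}_p^\times$ and the group of complex
roots of unity of $p'$-order, as in the definition of Brauer characters. For
$r\ge1$ let $\omega_r\in\overline{\FF}_p^\times$ correspond to
$e^{2\pi i/(p^r-1)}$. Then $\omega_r$ generates $\FF_{p^r}^\times$ and
\begin{equation}\label{norm}
\omega_d=\omega_r^{(p^r-1)/(p^d-1)}\qquad(d\mid r).
\end{equation}
Let $\Tr_r\colon\FF_{p^r}\to\FF_p$ be the trace. For $\lambda\in\CC^\times$ with
$\lambda^{p^r}=\lambda$ we define
\[\gamma_r(\lambda):=-\sum_{a=0}^{p^r-2}\lambda^a\zeta^{\Tr_r(\omega_r^a)}.\]
This is the negative of the Gauss sum of the character $\omega_r\mapsto\lambda$
of $\FF_{p^r}^\times$. Clearly $\gamma_r(1)=1$ and
$\gamma_r(\lambda^p)=\gamma_r(\lambda)$. If $\lambda\ne1$, then
$\sum_a\lambda^a=0$, so $\gamma_r(\lambda)\in(1-\zeta)\mathbb{Z}[\zeta,\lambda]$.
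We need two classical formulas (see \cite[Theorems~5.11 and~5.14]{LN}):
\begin{alignat}{2}
|\gamma_r(\lambda)|^2&=p^r&&\text{if }\lambda\ne1,\label{abs}\\
\gamma_r(\lambda)&=\gamma_d(\lambda)^{r/d}\qquad&&\text{if }d\mid r
\text{ and }\lambda^{p^d}=\lambda.\label{HD}
\end{alignat}
The second is the Hasse--Davenport relation. It applies because, by \eqref{norm},
the norm map takes $\omega_r$ to $\omega_d$.

For $g\in G$ we lift the eigenvalues of $g$ to $\CC$ and form the polynomial
\[f_g(t):=\prod_\lambda(t-\lambda)^{m(\lambda)}\in\CC[t]\]
of degree $n$, where $m(\lambda)$ is the multiplicity of the lifted eigenvalue
$\lambda$. Since $g$ is defined over $\FF_p$, the map $\lambda\mapsto\lambda^p$
permutes the roots of $f_g$ and preserves their multiplicities. For an orbit
$\Lambda$ of this permutation and $\lambda\in\Lambda$, put $m_\Lambda:=m(\lambda)$
and $\gamma_\Lambda:=\gamma_{|\Lambda|}(\lambda)$. Taking the product over all
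orbits, we obtain a class function
\[\psi\colon G\to\OO,\qquad\psi(g):=\prod_\Lambda\gamma_\Lambda^{m_\Lambda}.\]

\begin{Prop}\label{root}
The function $\psi$ has the following properties:
\begin{enumerate}
\item[\textup{(i)}] $\psi(1)=1$, and $\psi(g)\in(1-\zeta)\OO$ for $g\ne1$.
\item[\textup{(ii)}] $|\psi(g)|^2=|V:\C_V(g)|$ for all $g\in G$.
\item[\textup{(iii)}] $\psi\in R$.
\end{enumerate}
\end{Prop}
\begin{proof}
Every $g\in G$ is semisimple. Hence $m(1)=\dim\C_V(g)$, and $f_g$ has a root
$\lambda\ne1$ unless $g=1$. This gives (i), and \eqref{abs} gives
$|\psi(g)|^2=p^{n-m(1)}$, which is (ii). We prove (iii) in three steps.

\emph{Step 1: Some matrices over $R$.}
Let $a\ge0$, $r\ge1$ and $q:=p^r$. For every root $\lambda$ of $f_g$,
\begin{equation}\label{div}
(t-\lambda)^{m(\lambda)}\quad\text{divides}\quad(t^q-\lambda^q)^{m(\lambda^q)}.
\end{equation}
Thus $f_g(t)$ divides $f_g(t^q)$, and $h(t)\mapsto t^ah(t^q)$ defines a linear map
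on $\CC[t]/(f_g)$. Let $U_{a,r}(g)$ be its matrix in the basis
$1,t,\ldots,t^{n-1}$. Its columns are the remainders of the monomials $t^{a+jq}$
on division by the monic polynomial $f_g$. So its entries are integer polynomials,
independent of $g$, in the coefficients of $f_g$. As functions of $g$, these
coefficients are, up to sign, the Brauer characters of the exterior powers of $V$.
They are ordinary characters because $p\nmid|G|$. Therefore $U_{a,r}$ is a matrix
over $R$.

To compute its trace at $g$, write
$\CC[t]/(f_g)=\bigoplus_\lambda\CC[t]/((t-\lambda)^{m(\lambda)})$. By \eqref{div},
the $\lambda$-component of $t^ah(t^q)$ depends only on the $\lambda^q$-component
of $h$. Hence only the roots with $\lambda^q=\lambda$ contribute. For such a root,
\[t^a(t^q-\lambda)^j\equiv\lambda^aq^j(t-\lambda)^j\pmod{(t-\lambda)^{j+1}},\]
so the corresponding diagonal block is triangular in the basis $(t-\lambda)^j$,
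$0\le j<m(\lambda)$. It follows that
\begin{equation}\label{trace}
\tr U_{a,r}(g)=\sum_{\lambda^{p^r}=\lambda}\lambda^a
\sum_{j=0}^{m(\lambda)-1}p^{rj},
\end{equation}
where $\lambda$ runs over the distinct roots of $f_g$ with the indicated property.

\emph{Step 2: An Euler product.}
For $x=\omega_r^a\in\FF_{p^r}^\times$ with $0\le a\le p^r-2$, put
\[W_r(x):=\zeta^{\Tr_r(x)}U_{a,r}.\]
By \eqref{trace} we have $\tr W_r(x^p)=\tr W_r(x)$. Moreover,
$W_d(x)^k=W_{dk}(x)$ for $x\in\FF_{p^d}^\times$ and $k\ge1$. Indeed,
$\Tr_{dk}(x)=k\Tr_d(x)$ and $U_{a,d}^k=U_{b,dk}$ with $b=a(p^{dk}-1)/(p^d-1)$,
while $\omega_d^a=\omega_{dk}^b$ by \eqref{norm}.

Let $X$ be a set of representatives for the orbits of $x\mapsto x^p$ on
$\overline{\FF}_p^\times$, and let $d(x)$ be the length of the orbit of $x$. There
are finitely many orbits of each length, so we may define
\[L:=\prod_{x\in X}\det\bigl(1-W_{d(x)}(x)T^{d(x)}\bigr)^{-1}\in R[[T]].\]
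Now evaluate all functions at a fixed $g\in G$. The formal identity
$-\log\det(1-WT)=\sum_{k\ge1}\tr(W^k)T^k/k$ yields
\begin{align*}
\log L(g)
&=\sum_{x\in X}\sum_{k\ge1}\tr W_{kd(x)}(x)\,\frac{T^{kd(x)}}{k}
 =\sum_{r\ge1}\frac{T^r}{r}\sum_{x\in\FF_{p^r}^\times}\tr W_r(x)\\
&\overset{\eqref{trace}}{=}-\sum_{r\ge1}\frac{T^r}{r}
 \sum_{\lambda^{p^r}=\lambda}\gamma_r(\lambda)\sum_{j=0}^{m(\lambda)-1}p^{rj}
 \overset{\eqref{HD}}{=}-\sum_\Lambda\sum_{j=0}^{m_\Lambda-1}\sum_{k\ge1}
 \frac{\bigl(\gamma_\Lambda(p^jT)^{|\Lambda|}\bigr)^k}{k}.
\end{align*}
In the last step we used that $\lambda\in\Lambda$ satisfies
$\lambda^{p^r}=\lambda$ exactly when $r=k|\Lambda|$ for some $k$. Since
$U_{0,1}^r=U_{0,r}$, formula \eqref{trace} shows that $\log\det(1-U_{0,1}(g)T)$ is
given by the second line with all Gauss sums replaced by $1$. Consequently,
\begin{equation}\label{prod}
L(g)=\prod_\Lambda\prod_{j=0}^{m_\Lambda-1}
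\bigl(1-\gamma_\Lambda(p^jT)^{|\Lambda|}\bigr),\qquad
\det(1-U_{0,1}(g)T)=\prod_\Lambda\prod_{j=0}^{m_\Lambda-1}
\bigl(1-(p^jT)^{|\Lambda|}\bigr).
\end{equation}

\emph{Step 3: The leading coefficient.}
Both products in \eqref{prod} have degree $n$. Let $\sigma\in R$ be the
coefficient of $T^n$ in $\det(1-U_{0,1}T)$. By \eqref{prod}, the coefficient of
$T^n$ in $L$ is $\sigma\psi$, so $\sigma\psi\in R$. Also by \eqref{prod}, the
values $c_1,\ldots,c_s$ of $\sigma$ are powers of $p$ up to sign. Expanding
$\prod_i(\sigma-c_i)=0$ shows that $c:=c_1\cdots c_s$ lies in $\sigma R$. Hence
$c\psi\in R$. On the other hand, $|G|\psi\in R$ by the orthogonality relations,
because $\psi$ takes its values in $\OO$. Since $c$ and $|G|$ are coprime
integers, $\psi\in R$.
\end{proof}

For example, let $G$ be the dihedral group of order $8$ in $\GL(2,3)$. Then $\psi$
takes the value $-3$ on the central involution, $3$ on the elements of order $4$,
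and $-\sqrt{-3}$ on the reflections. Its multiplicities are $1$, $-1$, $-1$ and
$(1\pm\sqrt{-3})/2$.

With Proposition~\ref{root} in hand, Knörr's counting argument applies to every
module.

\begin{Thm}\label{kGV}
Let $V$ be a finite $\FF_p$-space and let $G\le\GL(V)$ be a $p'$-group. Then
$k(GV)\le|V|$.
\end{Thm}
\begin{proof}
We may assume that $V\ne0$. For $\chi\in\Irr(GV)$ and $\alpha\in\Irr(G)$, the
inner product $a_{\chi\alpha}:=[\psi\chi_G,\alpha]$ lies in $\OO$ by
Proposition~\ref{root}(iii). By part (i),
\[|G|a_{\chi\alpha}=\sum_{g\in G}\psi(g)\chi(g)\overline{\alpha(g)}
\equiv\chi(1)\alpha(1)\pmod{(1-\zeta)\OO}.\]
The degree $\alpha(1)$ divides $|G|$, and so does $\chi(1)$ by It\^o's
Theorem~\cite[Theorem~6.15]{IsaacsCT}. As
$(1-\zeta)\OO\cap\mathbb{Z}=p\mathbb{Z}$, we conclude that $a_{\chi\alpha}\ne0$.

Next, $|\C_{GV}(g)|=|\C_G(g)||\C_V(g)|$ for $g\in G$. Part (ii) and the second
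orthogonality relation give
\begin{equation}\label{sum}
\sum_{\chi,\alpha}|a_{\chi\alpha}|^2
=\frac{1}{|G|}\sum_{g\in G}|\psi(g)|^2\sum_\chi|\chi(g)|^2
=\frac{1}{|G|}\sum_{g\in G}|V||\C_G(g)|=|V|k(G).
\end{equation}
We average \eqref{sum} over the Galois group of $K/\mathbb{Q}$. This group is
abelian, so the conjugates of $|a_{\chi\alpha}|^2$ are positive real numbers.
Their product is a positive integer, and therefore their arithmetic mean is at
least $1$. The left side of \eqref{sum} has $k(GV)k(G)$ terms. Hence
$k(GV)k(G)\le|V|k(G)$.
\end{proof}

\section{Coprime automorphism groups}

The following standard facts can be found in \cite[Chapter~3]{IsaacsFGT}. A normal
Hall subgroup has a complement, and all complements are conjugate if the quotient
is abelian (Schur--Zassenhaus). If an abelian group $E$ acts coprimely on $H$,
then $\C_{H/M}(E)=\C_H(E)M/M$ for every $E$-invariant $M\unlhd H$, and $\C_P(E)$
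is a Sylow $p$-subgroup of $\C_H(E)$ for every $E$-invariant Sylow $p$-subgroup
$P$ of $H$. In this form they do not require the Feit--Thompson Theorem.

The next lemma removes the need to consider simple groups. The construction of $V$
is essentially that of Hartley and Turull~\cite{HT}.

\begin{Lem}\label{abelian}
Let $H$ be a finite group and let $A\le\Aut(H)$ have order coprime to $|H|$. Then
$A$ acts faithfully on an abelian group $V$ such that $|V|=|H|$ and
$k(H\rtimes A)\le k(V\rtimes A)$.
\end{Lem}
\begin{proof}
Let $G:=H\rtimes A$. For each prime $p$ dividing $|H|$ choose a Sylow $p$-subgroup
$P$ of $H$. By the Frattini argument, a complement $A_p$ of $\N_H(P)$ in $\N_G(P)$
is a complement of $H$ in $G$. Thus $A\cong G/H\cong A_p$ acts on $P$, and hence
on the direct product $V_p$ of the factors of the derived series of $P$. Put
$V:=\prod_pV_p$.

Let $E\le A$ be abelian, with image $E_p$ in $A_p$. Then $E$ and $E_p$ are
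complements of $H$ in $HE$, so they are conjugate. The facts above give
$|\C_H(E)|_p=|\C_H(E_p)|_p=|\C_P(E_p)|=|\C_{V_p}(E)|$. Therefore
\begin{equation}\label{fix}
|\C_V(E)|=|\C_H(E)|\qquad\text{for every abelian }E\le A.
\end{equation}
Taking $E$ trivial or cyclic, we see that $|V|=|H|$ and that $A$ acts faithfully
on $V$.

For $Y\in\{H,V\}$ let $A$ act by conjugation on
$\Omega(Y):=\{(a,y)\in A\times Y:y^a=y\}$. By Burnside's Lemma the number of
orbits is
\[\frac{1}{|A|}\sum_{\substack{a,b\in A\\ab=ba}}|\C_Y(\langle a,b\rangle)|.\]
By \eqref{fix} this number, say $w$, is the same for $H$ and $V$.

Every element of $G$ is a commuting product $sy$, where $y\in H$ and $s$ has order
coprime to $|H|$. Schur--Zassenhaus in $H\langle s\rangle$ shows that $s$ is
conjugate to an element of $A$. So every class of $G$ contains some $ay$ with
$(a,y)\in\Omega(H)$, and $k(G)\le w$.

Finally, let $(a,y),(a',y')\in\Omega(V)$ and suppose that $(ay)^{vb}=a'y'$ with
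$v\in V$ and $b\in A$. Reducing modulo $V$ gives $a^b=a'$. By uniqueness of the
decomposition into commuting factors of these coprime orders, $y'=y^{vb}=y^b$.
Hence distinct orbits on $\Omega(V)$ give distinct classes, and
$w\le k(V\rtimes A)$.
\end{proof}

From now on $\pi$ is a set of primes. A finite group is \emph{$\pi$-separable} if
each of its composition factors is a $\pi$-group or a $\pi'$-group. We will use
Nagao's elementary inequality $k(G)\le k(N)k(G/N)$ for $N\unlhd G$
(\cite[Lemma~1]{Nagao}).

\begin{Thm}\label{pi}
If $G$ is $\pi$-separable and $\pcore_{\pi'}(G)=1$, then $k(G)\le|G|_\pi$. In
particular, $k(H\rtimes A)\le|H|$ for every finite group $H$ and every
$A\le\Aut(H)$ of order coprime to $|H|$.
\end{Thm}
\begin{proof}
If a $\pi'$-group $A$ acts on a $\pi$-group $H$, then
$\pcore_{\pi'}(H\rtimes A)=\C_A(H)$. So the second assertion follows from the
first.

Let $G$ be any counterexample of least order to the first assertion. We claim that
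$G/M$ is a $\pi'$-group whenever $1\ne M\unlhd G$. Put $N/M:=\pcore_{\pi'}(G/M)$.
Then $\pcore_{\pi'}(N)=1$ and $\pcore_{\pi'}(G/N)=1$. If $N<G$, minimality gives
\[k(G)\le k(N)k(G/N)\le|N|_\pi|G/N|_\pi=|G|_\pi.\]
Hence $N=G$, as claimed.

Applying the claim to $H:=\pcore_\pi(G)\ne1$, we get $G=H\rtimes A$ with a
$\pi'$-group $A$ acting faithfully on $H$. The group $V\rtimes A$ from
Lemma~\ref{abelian} is then another counterexample of the same order. By the claim
for this group, $V$ is a minimal normal subgroup of $V\rtimes A$. So $V$ is
elementary abelian, and Theorem~\ref{kGV} gives a contradiction.
\end{proof}

\section{Characters in $\pi$-blocks}

Let $G$ be $\pi$-separable. Its \emph{$\pi$-blocks} are the classes of the
equivalence relation on $\Irr(G)$ generated by lying in a common $p$-block for
some $p\in\pi$. As usual, $k(B)$ is the number of characters in a $\pi$-block $B$.
Let $N:=\pcore_{\pi'}(G)$, let $\theta\in\Irr(N)$ lie under a character of $B$,
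and let $G_\theta$ be its stabilizer. Slattery's results
\cite[Theorems~2.8 and~2.10]{Slattery1} and his recursive definition of
\emph{defect groups} \cite[Definition~2.2]{Slattery2} read as follows.
\begin{enumerate}
\item[(a)] If $G_\theta=G$, then $B$ is the set $\Irr(G|\theta)$ of all
irreducible characters over $\theta$. Its defect groups are the Hall
$\pi$-subgroups of $G$.
\item[(b)] If $G_\theta<G$, then induction is a bijection $b\to B$ for a unique
$\pi$-block $b$ of $G_\theta$ over $\theta$. The defect groups of $B$ are the
$G$-conjugates of those of $b$.
\end{enumerate}
The final step is the same as in \cite{Nagao,Sambale}.

\begin{Thm}\label{main}
Every $\pi$-block $B$ of a $\pi$-separable group $G$ satisfies $k(B)\le|D|$, where
$D$ is a defect group of $B$.
\end{Thm}
\begin{proof}
In case (b) we pass to $b$ and use induction on $|G|$. In case (a) we have
Gallagher's bound $\lvert\Irr(G|\theta)\rvert\le k(G/N)$ for the invariant
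character $\theta$ (see \cite{Gallagher} or \cite[Problem~11.10]{IsaacsCT}). Since
$\pcore_{\pi'}(G/N)=1$, Theorem~\ref{pi} yields
\[k(B)\le k(G/N)\le|G/N|_\pi=|D|.\qedhere\]
\end{proof}

For $\pi=\{p\}$ this is Brauer's $k(B)$-Conjecture for $p$-solvable groups.

\begin{thebibliography}{99}

\bibitem{Brauer}
R. Brauer, \textit{On blocks of characters of groups of finite order. II},
Proc. Nat. Acad. Sci. U.S.A. \textbf{32} (1946), 215--219.

\bibitem{Deligne}
P. Deligne, \textit{Les constantes des équations fonctionnelles des fonctions
$L$}, in: Modular functions of one variable II, Lecture Notes in Math., Vol. 349,
Springer, Berlin, 1973, 501--597.

\bibitem{Gallagher}
P.~X. Gallagher, \textit{The number of conjugacy classes in a finite group},
Math. Z. \textbf{118} (1970), 175--179.

\bibitem{GMRS}
D. Gluck, K. Magaard, U. Riese and P. Schmid, \textit{The solution of the
$k(GV)$-problem}, J. Algebra \textbf{279} (2004), 694--719.

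\bibitem{Gow}
R. Gow, \textit{On the number of characters in a block and the $k(GV)$ problem for
self-dual $V$}, J. London Math. Soc. (2) \textbf{48} (1993), 441--451.

\bibitem{HT}
B. Hartley and A. Turull, \textit{On characters of coprime operator groups and the
Glauberman character correspondence}, J. Reine Angew. Math. \textbf{451} (1994),
175--219.

\bibitem{Helm}
D. Helm, \textit{Curtis homomorphisms and the integral Bernstein center for
$\GL_n$}, Algebra Number Theory \textbf{14} (2020), 2607--2645.

\bibitem{IsaacsCT}
I.~M. Isaacs, \textit{Character theory of finite groups}, AMS Chelsea Publishing,
Providence, RI, 2006.

\bibitem{IsaacsFGT}
I.~M. Isaacs, \textit{Finite group theory}, Graduate Studies in Mathematics,
Vol. 92, American Mathematical Society, Providence, RI, 2008.

\bibitem{Knorr}
R. Knörr, \textit{On the number of characters in a $p$-block of a $p$-solvable
group}, Illinois J. Math. \textbf{28} (1984), 181--210.

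\bibitem{Kondo}
T. Kondo, \textit{On Gaussian sums attached to the general linear groups over
finite fields}, J. Math. Soc. Japan \textbf{15} (1963), 244--255.

\bibitem{LS}
T.-J. Li and J. Shotton, \textit{On endomorphism algebras of Gelfand--Graev
representations II}, arXiv:2205.05601.

\bibitem{LN}
R. Lidl and H. Niederreiter, \textit{Finite fields}, 2nd edition, Cambridge
University Press, Cambridge, 1997.

\bibitem{Liu}
Y. Liu, \textit{$\pi$-forms of Brauer's $k(B)$-conjecture and Olsson's
conjecture}, Algebr. Represent. Theory \textbf{14} (2011), 213--215.

\bibitem{Nagao}
H. Nagao, \textit{On a conjecture of Brauer for $p$-solvable groups}, J. Math.
Osaka City Univ. \textbf{13} (1962), 35--38.

\bibitem{PP}
P.~P. Pálfy and L. Pyber, \textit{Small groups of automorphisms}, Bull. London
Math. Soc. \textbf{30} (1998), 386--390.

\bibitem{RT}
G.~R. Robinson and J.~G. Thompson, \textit{On Brauer's $k(B)$-problem}, J. Algebra
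\textbf{184} (1996), 1143--1160.

\bibitem{Sambale}
B. Sambale, \textit{Solution of Brauer's $k(B)$-conjecture for $\pi$-blocks of
$\pi$-separable groups}, Forum Math. \textbf{30} (2018), 1061--1064.

\bibitem{Schmid}
P. Schmid, \textit{The solution of the $k(GV)$ problem}, ICP Advanced Texts in
Mathematics, Vol. 4, Imperial College Press, London, 2007.

\bibitem{Slattery1}
M.~C. Slattery, \textit{Pi-blocks of pi-separable groups. I}, J. Algebra
\textbf{102} (1986), 60--77.

\bibitem{Slattery2}
M.~C. Slattery, \textit{Pi-blocks of pi-separable groups. II}, J. Algebra
\textbf{124} (1989), 236--269.

\bibitem{Yan}
Q. Yan, \textit{An answer to Thompson's question on nilpotent injectors and
conjugacy classes}, arXiv:2612.03674.

\end{thebibliography}
\end{document}
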